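\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{follow}[theorem]{Corollary}
\newtheorem{pr}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\begin{center}
{\Large\bf Absolute Continuity of Quantum Hall Effect Hamiltonians with Trigonometric Potentials}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\medskip

{\bf Abstract.} {\small Let $H$ be the two-dimensional Schr\"odinger operator with a constant magnetic field $b>0$ and a non-constant periodic potential $W$. It has long been asked whether the spectrum of $H$ is absolutely continuous when the magnetic flux is rational. The answer is positive for generic $W$, and negative for certain smooth $W$. We prove that it is positive for every trigonometric polynomial $W$ and every rational flux, with no restriction on the size of $W$ or on the energy. Previously this was known for the fluxes $1/Q$, $Q\in\mathbb N$. We also show that $H$ has no eigenvalues at any irrational flux, so that its integrated density of states is continuous for all $b$. At large complex quasi-momenta we reduce $H$ to an effective Hamiltonian on the lowest Landau level, whose coefficients are factorially small tunnelling amplitudes. We compute these amplitudes by a complex WKB method and deduce that the effective Hamiltonian is bounded below.}

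\section{Introduction}

This article is devoted to the operator
$$
H=H(b,W):=(-i\nabla-{\bf A})^2+W,\qquad {\bf A}(x):=\tfrac b2(-x_2,x_1),
$$
self-adjoint in $L^2(\R^2)$. The magnetic field $b>0$ is constant, and the real bounded potential $W$ is periodic with respect to a lattice $\Lambda\subset\R^2$. The number $b\,|\R^2/\Lambda|/2\pi$ is called the flux.

If $W$ is constant, the spectrum consists of the Landau levels $b(2j-1)+W$, $j\in\mathbb N$, which are eigenvalues of infinite multiplicity. For general $W$ and rational flux, the spectrum has a band structure and no singular continuous part, and the eigenvalues are exactly the bands which degenerate to a point (see \cite{FS,Ku}). The basic question is whether a non-constant $W$ gives a positive length to every band. It is raised by Klopp \cite{Kl}, and is discussed by Miranda and Raikov \cite{MR}, whose results on the discrete spectrum require the non-constancy of a band as a hypothesis.

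The known answers are of three kinds.
\begin{itemize}
\item At rational flux, the spectrum is absolutely continuous for a dense $G_\delta$ set of potentials (Klopp \cite{Kl}; see also Danilov \cite{D2,D4}).
\item If the flux equals $1/Q$, $Q\in\mathbb N$, Danilov proved absolute continuity for non-constant trigonometric polynomials \cite{D1} and for potentials which are not $C^\infty$ \cite{D3}.
\item There exist non-constant smooth periodic potentials for which a Landau level remains an eigenvalue (Danilov \cite{D5}; for related operators see Novikov and Veselov \cite{NV}).
\end{itemize}
Thus some hypothesis on $W$ is necessary. The standard models of electrons in a periodic medium and a magnetic field have trigonometric potentials. Yet even for the potential $U_1\cos x_1+U_2\cos x_2$ of Thouless, Kohmoto, Nightingale and den Nijs \cite{TKNN}, the question has been open, to our knowledge, at general flux and coupling.

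Our aim is to prove that {\em if $W$ is a non-constant periodic trigonometric polynomial, then $H(b,W)$ has no eigenvalues for any $b>0$}. In particular, its spectrum is purely absolutely continuous at every rational flux.

We start from the method of complex quasi-momenta of Thomas \cite{T}. Without a magnetic field the free operator has a small inverse at suitable large complex quasi-momenta. With a field it keeps an approximate kernel, a copy of the lowest Landau level, and one has to show that $W$ removes this kernel. For a trigonometric polynomial the effect appears only at order $T$ of perturbation theory, $T$ being the size of the quasi-momentum, and is roughly of size $(T!)^{-2}$. It is described by a scalar if the flux is $1/Q$, but by a matrix or an operator otherwise. In general the leading term of this operator is that of a lattice of point impurities, and has a large kernel itself. We show that the points in fact have a small Gaussian width, and that this removes the whole kernel.

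In Section \ref{s2} we collect the properties of $H$ which hold for every bounded periodic $W$, including a version of the Thomas argument for irrational flux. Section \ref{s3} contains the main results: Theorem \ref{t1} introduces the effective Hamiltonian, and Theorem \ref{t2} with Corollary \ref{f1} gives the absence of eigenvalues and the absolute continuity. The proofs are in Section \ref{s4}.

\section{Basic spectral properties of $H$}\label{s2}

We identify $\xi\in\R^2$ with $\xi_1+i\xi_2\in\C$. For $\xi,x\in\C^2$ we write $\xi^\pm:=\xi_1\pm i\xi_2$, $\xi\cdot x:=\xi_1x_1+\xi_2x_2$, and $e_\xi(x):=e^{i\xi\cdot x}$. Let $\Lambda^*$ be the set of $\xi\in\R^2$ for which $e_\xi$ is $\Lambda$-periodic. Scalar products are antilinear in the first argument. An operator $L$ is called {\em bounded below} if $\|Lu\|\ge c\|u\|$ on its domain, with some $c>0$.

Set $\Pi:=-i\nabla-{\bf A}$, $a:=\Pi_1+i\Pi_2$, and $h:=2b$. Then $H=a^*a+b+W$, and
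\begin{equation}\label{comm}
[a,a^*]=h,\qquad ae_\xi=e_\xi(a+\xi),\qquad a^*e_\xi=e_\xi(a^*+\bar\xi),\qquad \xi\in\R^2.
\end{equation}
Fix $E\in\R$. For $t\in\C$ introduce the operator
$$
L(t):=(a^*-\bar t)a+W+b-E
$$
on the domain of $a^*a$. As a differential expression, $L(t)=e^{i\bar tx^+/2}(H-E)e^{-i\bar tx^+/2}$.

If the flux is rational, choose a sublattice $\Lambda_0\subset\Lambda$ with integer flux $n_0$. The magnetic translations by $\Lambda_0$ commute, and $L^2(\R^2)$ is the direct integral of the spaces of magnetic Bloch functions with real quasi-momentum. We call these spaces {\em fibres}; their scalar product is the integral over $\R^2/\Lambda_0$. Multiplication by $e_\xi$, $\xi\in\R^2$, maps each fibre unitarily onto a fibre, which is the same one if $\xi\in\Lambda^*$.

From now on, $\cH$ stands for $L^2(\R^2)$ if the flux is irrational, and for a fibre if it is rational. We use the same symbols for the operators in all fibres, and all estimates are uniform with respect to the fibre.

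\begin{pr}\label{p1}
If $E$ is an eigenvalue of $H$, then there is no $t\in\C$ and no $\cH$ such that $L(t)$ is bounded below in $\cH$.
\end{pr}
\begin{proof}
For rational flux this is the argument of \cite{T}. On a fixed fibre, the operators $(a^*+k^-)(a+k^+)+W+b-E$, $k\in\C^2$, form an analytic Fredholm family of index zero. They are non-invertible for a set of real $k$ of positive measure, and hence for all $k\in\C^2$. Take $k^+=0$, $k^-=-\bar t$.

For irrational flux we count dimensions, in the spirit of \cite{BK}. Let $\mathbb P$ be the eigenprojection, and $\chi_R$ the characteristic function of the union of the lattice cells contained in the disc $|x|<R$. By elliptic regularity, $K_R:=\chi_R\mathbb P\chi_R$ is of trace class. Since $\mathbb P\ne0$ commutes with the magnetic translations by $\Lambda$, we have ${\rm Tr}\,K_R\le CR^2$ and ${\rm Tr}\,K_R^2\ge cR^2$ for large $R$. As $0\le K_R\le1$, there is a subspace $X\subset{\rm Ran}\,\mathbb P$ of dimension at least $c'R^2$ on which $\|\chi_Ru\|\ge c'\|u\|$.

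On the annulus $\mathcal O:=\{\,||x|-2R|<\epsilon R\}$, $0<\epsilon<1$, put $\phi:=-(|x|-2R)^2$. Then
$$
e^\phi ae^{-\phi}=(\Pi_1-\partial_2\phi)+i(\Pi_2+\partial_1\phi),\qquad
e^\phi a^*e^{-\phi}=(\Pi_1+\partial_2\phi)-i(\Pi_2-\partial_1\phi).
$$
Since $|\Delta\phi|\le4$, each of the forms $\|e^\phi ae^{-\phi}v\|^2$ and $\|e^\phi a^*e^{-\phi}v\|^2$ on $H_0^1(\mathcal O)$ differs by at most $(b+4)\|v\|^2$ from the form of a Dirichlet magnetic Laplacian. By the diamagnetic bound on the heat trace, such a Laplacian has at most $eN|\mathcal O|/4\pi$ eigenvalues below $N$. Fix $N:=b+5+\|W+b-E\|_\infty$. Imposing at most $C\epsilon R^2$ linear conditions on $g\in H_0^2(\mathcal O)$, we get $\|e^\phi a^*ag\|\ge(N-b-4)\|e^\phi g\|$, and so $\|e^\phi(H-E)g\|\ge\|e^\phi g\|$.

Take $g=\chi u$, where $u\in X$ and $\chi\in C_0^\infty(\mathcal O)$ equals one except within distance one of $\partial\mathcal O$. If $\epsilon$ is small, some $u$ with $\|u\|=1$ satisfies all the conditions. Its $L^2$-norm on $\{||x|-2R|<2\}$ is then $O(e^{-cR^2})$. Cutting $u$ off at $|x|=2R$ and using interior elliptic estimates, we obtain $v$ supported in $|x|\le 2R+1$, with $\|v\|\ge c'$ and $\|(H-E)v\|=O(e^{-cR^2})$. Multiplication by $e^{i\bar tx^+/2}$ changes these norms by factors $e^{O(R)}$. It remains to let $R\to\infty$.
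\end{proof}

Next we recall the Bargmann representation. Let $\cK:={\rm Ker}\,a\subset\cH$ be the lowest Landau level, and $P$ the orthogonal projection onto it. Every $u\in\cH$ is an orthogonal sum $\sum_{j\ge0}(a^*)^jf_j$ with $f_j\in\cK$. Put $\hat u(\zeta):=\sum_j\zeta^jf_j$. Then $a^*$ acts as $\zeta$, $a$ acts as $h\partial_\zeta$, and
$$
\|u\|^2=\int_\C\|\hat u(\zeta)\|^2d\mathfrak g(\zeta),\qquad d\mathfrak g(\zeta):=(\pi h)^{-1}e^{-|\zeta|^2/h}d^2\zeta.
$$
The unitary operators $U_\xi:=e_\xi\exp((\bar\xi a-\xi a^*)/h)$ are magnetic translations. They commute with $a$ and $a^*$, and satisfy $U_{j\xi}=U_\xi^j$ and $U_\xi U_\theta U_\xi=U_{\theta+2\xi}$. We have
\begin{equation}\label{barg}
\widehat{e_\xi u}(\zeta)=e^{\xi\zeta/h-|\xi|^2/2h}\,U_\xi\hat u(\zeta-\bar\xi),\qquad Pe_\xi P=e^{-|\xi|^2/2h}U_\xi P.
\end{equation}
Hence, for polynomials $q_1,q_2$ and $f,g$ in the lowest Landau level,
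\begin{equation}\label{pair}
\langle q_1(a^*)g,e_\theta q_2(a^*)f\rangle=\langle g,e_\theta f\rangle\int\overline{q_1(\zeta+\bar\theta)}\,q_2(\zeta-\bar\theta)\,d\mathfrak g(\zeta).
\end{equation}
The function $[u](\xi):=\|\hat u(\bar\xi)\|e^{-|\xi|^2/2h}$ measures the size of $u$ at the kinetic momentum $\xi\in\R^2$. It satisfies
\begin{equation}\label{br}
[u]\le\|u\|,\qquad[e_\eta u](\xi)=[u](\xi-\eta),\qquad|\langle u,v\rangle|\le(\pi h)^{-1}\int[u][v]\,d\xi.
\end{equation}

Finally, for $f\in\cK$ and $\omega\in\R^2$ we can write
\begin{equation}\label{loc}
f(\omega+x)=e^{ib\im(\bar\omega x^+)/2}\,e^{-b|x|^2/4}f_\omega(x^+)
\end{equation}
with an entire function $f_\omega$. Let $Z\subset\R^2$ be a non-empty finite union of cosets of $\Lambda$. If the flux is rational, sums over $Z$ and the space $\ell^2(Z)$ refer to a set of representatives of $Z/\Lambda_0$. By the Cauchy estimates, the maps $J_j:\cK\to\ell^2(Z)$, $(J_jf)_\omega:=f_\omega^{(j)}(0)/j!$, are bounded.

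\begin{lemma}\label{l1}
There exist an integer $n\ge0$ and a space $\cH$ such that $(J_j)_{j<n}$ is surjective and $(J_j)_{j\le n}$ is bounded below on $\cK$.
\end{lemma}
\begin{proof}
Let $d$ be the number of points of $Z$ per unit area, and $n:=\lfloor b/2\pi d\rfloor$. By the theorems of Brekke and Seip \cite{BS} on multiple interpolation and sampling, the map $(J_j)_{j<m}$ on the lowest Landau level of $L^2(\R^2)$ is surjective if $md<b/2\pi$, and is bounded below if $md>b/2\pi$. At irrational flux equality cannot occur, and the claim follows.

At rational flux, $\cK$ is the space of holomorphic sections of a line bundle of degree $n_0$ on $\C/\Lambda_0$, and every such bundle arises from some fibre. The divisor $nZ$ has degree at most $n_0$. Choose a bundle different from $\mathcal O(nZ)$; then surjectivity follows from the Riemann--Roch theorem. The second map is injective since $(n+1)Z$ has degree greater than $n_0$.
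\end{proof}

\section{Main Results}\label{s3}

\subsection{Notations. Auxiliary results}

Let now $W$ be a non-constant real $\Lambda$-periodic trigonometric polynomial. Write
$$
W+b-E=\sum_{\eta\in\mathcal F}w_\eta e_\eta,\qquad w_\eta\ne0,\qquad \mathcal F\subset\Lambda^*.
$$
After a rotation, a dilation and a translation, we may assume that $1=(1,0)$ is an element of $\mathcal F$ of maximal modulus, and that $w_1>0$. Fix $\delta\in(0,1/10)$ such that
\begin{equation}\label{delta}
2(1-\eta_1)\ge3\delta,\qquad\eta\in\mathcal F\setminus\{1\}.
\end{equation}
All asymptotic symbols refer to a parameter $T\to\infty$, and are uniform in the other variables. The positive constants $c,C$ do not depend on $T$, while $C_T$ may. Set
$$
\varphi(s):=\int_0^s\ln\frac{r(T-r)}{w_1}\,dr,\qquad 0\le s\le T,
$$
and extend $\varphi$ to $\R$ by its values at the endpoints. Then $e^{-\varphi(T)}=(w_1/T^2)^Te^{2T}$, and
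\begin{equation}\label{phi}
\varphi(s)+\varphi(T-s)=\varphi(T),\qquad|\varphi(s)-\varphi(s')|\le C(1+|s-s'|)\ln T.
\end{equation}
For fixed $\vartheta\in(0,1]$ put $\varphi_\vartheta(\xi):=\varphi(\min\{\xi_1,\vartheta T\})$ and $\|u\|_\vartheta:=\sup e^{\varphi_\vartheta}[u]$. The next lemma is an Agmon estimate in momentum space.

\begin{lemma}\label{l2}
Let $|t-T|\le T^{1-\delta}$, with $T$ large. Then for $u$ in the domain of $L=L(t)$,
$$
\|u\|_\vartheta\le e^{o(T)}(\|Pu\|+\|Lu\|_\vartheta),\qquad\|u\|\le C_T(\|Pu\|+\|Lu\|).
$$
\end{lemma}
\begin{proof}
Put $\epsilon:=(\ln T)^{-2}$. Define $\psi=\psi(\xi_1)$ by $\psi(0)=0$, $\psi'(s)=\ln((1-\epsilon)s(T-s)/w_1)$ for $\epsilon T\le s\le(\vartheta-\epsilon)T$, and $\psi'=0$ elsewhere. Then $\psi=\varphi_\vartheta+o(T)$. The numbers $M:=\sup e^\psi[u]$ and $M':=\sup e^\psi[Lu]$ are finite. By \eqref{br},
$$
|\xi-t|\,e^{\psi(\xi_1)}[au](\xi)\le M\sum_\eta|w_\eta|e^{\psi(\xi_1)-\psi(\xi_1-\eta_1)}+M'.
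$$
In the strip $\epsilon T\le\xi_1\le(\vartheta-\epsilon)T+1$, the sum is at most $(1-\epsilon)\xi_1(T-\xi_1)+O(T^{2-3\delta})$, and $|\xi-t|\ge T-\xi_1-T^{1-\delta}$. Outside the strip the sum is bounded. Therefore
\begin{equation}\label{au}
e^\psi[au]\le\begin{cases}(1-\epsilon/2)|\xi|M+M'&\text{in the strip},\\ C(M+M')(1+|\xi-t|)^{-1}&\text{outside it}.\end{cases}
\end{equation}
For $|\xi-t|\le1$ we have used the inequality $[v](\xi)\le C\max_{|\xi'-\xi|=2}[v](\xi')$, which is the maximum principle for $\widehat{e_{-\xi}v}$. Integrating $h\hat u'=\widehat{au}$ along a ray, we get
\begin{equation}\label{ray}
[u](\xi)\le\|Pu\|e^{-|\xi|^2/2h}+\frac1h\int_0^{|\xi|}e^{(r^2-|\xi|^2)/2h}[au](r\xi/|\xi|)\,dr.
\end{equation}
If $|\xi|<\epsilon T$, the last term is $O((M+M')/T)$. If $|\xi|\ge\epsilon T$, we use \eqref{au}, the bound $0\le\psi'\le3\ln T$, and
$$
\frac1h\int_0^{|\xi|}e^{(r^2-|\xi|^2)/2h+3(|\xi|-r)\ln T}dr=\frac{1+O(|\xi|^{-1}\ln T)}{|\xi|}.
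$$
Altogether $M\le\|Pu\|+(1-\epsilon/4)M+CM'$, which gives the first estimate. For fixed $T$, \eqref{au} and \eqref{ray} imply $[u](\xi)\le C_T(M+M')(1+|\xi|)^{-2}$, which gives the second.
\end{proof}

We will also use the saddle point method in the following standard form. Let $\Psi(y,\varrho)$ be holomorphic near the origin of $\C^m\times\C^{m'}$, with $\nabla_y\Psi(0,0)=0$ and $\re\nabla_y^2\Psi(0,0)<0$. Denote by $y(\varrho)$ the critical point of $\Psi(\cdot,\varrho)$ near $0$. Assume that $\varrho=\varrho_T\to0$, and that holomorphic functions $F_T$ converge to $F$ uniformly near $0$. Then for a small real ball $\mathcal O$ centred at $0$,
\begin{equation}\label{saddle}
\int_{\mathcal O}e^{T\Psi(y,\varrho)}F_T(y)\,dy=T^{-m/2}e^{T\Psi(y(\varrho),\varrho)}\,(C_\Psi F(0)+o(1)),\qquad C_\Psi\ne0.
\end{equation}
Indeed, one moves $\mathcal O$ to $y(\varrho)+\mathcal O$ with an exponentially small relative error, and rescales by $T^{-1/2}$.

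\subsection{The effective Hamiltonian}

Put $\cP:=\{\eta\in\mathcal F\setminus\{1\}:\eta_1\ge1/2\}$. Fix $\beta\in\R$ with $2|\beta|\le\delta$, and set $\ell(\xi):=\xi_1+\beta\xi_2$. We take $\beta$ so small that $\ell(\eta)<1/2$ for all $\eta\in\mathcal F$ with $\eta_1<1/2$. Define $\eps(x)=(\eps_\eta(x))_{\eta\in\cP}$ by
$$
\eps_\eta(x):=w_\eta w_1^{-\eta_1}\,T^{2\ell(\eta)-2}e_\eta(x).
$$
By \eqref{delta}, $\eps(x)=O(T^{-2\delta})$ for bounded $\im x$. The set $\cL:=\{x\in\R^2:x_1\in2\pi\Z\}$ is $\Lambda$-invariant, and $\cL/\Lambda$ is a finite union of circles. By ${\rm B}$ we denote the Euler beta function; note that ${\rm B}(\eta,\bar\eta)>0$ for $\eta\in\cP$.

\begin{theorem}\label{t1}
There exists a function $\Phi$, independent of $T$ and holomorphic near the point $\nu=(1,0)$, $\eps=0$ of $\C^2\times\C^\cP$, which satisfies
\begin{equation}\label{Phi}
\Phi(\nu,\eps)=\sum_{\eta\in\cP}{\rm B}(\eta,\bar\eta)\eps_\eta+O(|\nu-(1,0)|^2+|\eps|^2)
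\end{equation}
and has the following property. Fix $\varsigma\in\R$, and let $\tau_0\in\Lambda^*$, $\tau_0=T+O(T^{1-2\delta})$. Then there is a function $A(x,\tau)=1+o(1)$, $\Lambda$-periodic in $x$, defined for $x_1\in2\pi\Z$ and holomorphic in $(x_2,\tau)\in\C\times\C^2$ for $|\im x_2|<1/100$, $|\tau-\tau_0|<2\sqrt T$, such that the following holds for large $T$. Put
\begin{align}
I(\tau)&:=\int_{\cL/\Lambda}\exp\big(-i\tau\cdot x+T\Phi(\tau/T,\eps(x))\big)A(x,\tau)\,dx_2,\qquad \tau\in\Lambda^*,\label{I}\\
\cM&:=\sum_{\theta\in\Lambda^*,\ |\theta|\le\sqrt T}I(\tau_0+\theta)\,e^{\varsigma\theta_1}Pe_\theta P.\label{M}
\end{align}
If for some $\cH$ we have $\|\cM f\|\ge e^{-o(T)}\|f\|$ on $\cK$, then there is $t=\tau_0+O(\ln T)$ such that $L(t)$ is bounded below, in $L^2(\R^2)$ if the flux is irrational, and in some fibre if it is rational.
\end{theorem}

Theorem \ref{t1} is proved in Subsections \ref{ss41} and \ref{ss42}.

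\medskip
{\em Remark}: Up to an explicit factor, $I(\tau)$ is the amplitude of tunnelling from the momentum $0$ to the momentum $\tau$. It is a two-dimensional magnetic analogue of the quantity which governs the high gaps of the Hill operator with a trigonometric potential (see Avron and Simon \cite{AS}, and Grigis \cite{G}).

\subsection{Absence of eigenvalues and absolute continuity}

\begin{theorem}\label{t2}
Let $W$ be a non-constant real trigonometric polynomial, periodic with respect to a lattice in $\R^2$. Then for every $b>0$ the operator $H(b,W)$ has no eigenvalues.
\end{theorem}

Theorem \ref{t2} is proved in Subsection \ref{ss43}. The jump of the integrated density of states at $E$ is the trace per unit area of the projection onto ${\rm Ker}(H-E)$. Moreover, at rational flux $H$ has no singular continuous spectrum \cite{FS}. Thus we obtain

\begin{follow}\label{f1}
Under the hypotheses of Theorem \ref{t2}, the integrated density of states of $H(b,W)$ is continuous on $\R$ for every $b>0$. If the flux is rational, the spectrum of $H(b,W)$ is purely absolutely continuous.
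\end{follow}

{\em Remarks}: (i) By \cite{D5}, Theorem \ref{t2} and Corollary \ref{f1} become false if trigonometric polynomials are replaced by smooth periodic functions.

(ii) An edge potential $W=W(x_1)$, as in \cite{MR}, has an arbitrary period in $x_2$, so its flux can be taken equal to one and \cite{D1} applies. The new case is that of genuinely two-dimensional potentials.

(iii) At irrational flux we do not determine the type of the continuous spectrum. By analogy with the critical Harper operator, absolute continuity should not be expected there in general.

\section{Proofs of the Main Results}\label{s4}

\subsection{Approximate solutions}\label{ss41}

Let $\alpha_\xi$, $\xi\in\Lambda^*$, be polynomials, only finitely many of them non-zero, and let $f\in\cK$. By \eqref{comm},
\begin{equation}\label{rho}
\begin{gathered}
L(t)\sum_\xi e_\xi\alpha_\xi(\bar t-a^*)f=\sum_\xi e_\xi\rho_\xi(\bar t-a^*)f,\\
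\rho_\xi(\kappa):=\sum_\eta w_\eta\alpha_{\xi-\eta}(\kappa)-(\kappa-\bar\xi)(\xi-h\partial_\kappa)\alpha_\xi(\kappa).
\end{gathered}
\end{equation}
We will solve the scalar system $\rho_\xi=0$ approximately for $|\xi|\le0.6\,T$. A direct WKB ansatz would meet a turning point at $\xi=T/2$. We remove it by the substitution
\begin{equation}\label{sub}
\alpha_\xi(\kappa)=\Big(\frac{w_1}{T^2}\Big)^{\xi_1}\frac{G(\kappa)}{G(\kappa-\bar\xi)}\,\gamma_\xi(\kappa/T),\qquad G(\kappa):=\frac{T^\kappa}{\Gamma(\kappa)}.
\end{equation}
Let $\gamma(x,k):=\sum_\xi\gamma_\xi(k)e_\xi(x)$, and let $D$, $\bar D$ be the derivations which multiply $e_\xi$ by $\xi$, $\bar\xi$. Put $\mu_\eta:=w_\eta w_1^{-\eta_1}T^{2\eta_1-2}$. Since $G(\kappa+1)=TG(\kappa)/\kappa$, the system $\rho_\xi=0$ becomes
\begin{equation}\label{eq}
(D-hT^{-1}\partial_k-Te_1)\gamma=V(\bar D/T)\gamma,\qquad V(p):=T\sum_{\eta\ne1}\mu_\eta e_\eta m_\eta(k,p)+h\,m(k,p),
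\end{equation}
where the factors $e_\eta$ stand to the left of $\bar D$, and
\begin{align*}
m_\eta(k,p)&:=\frac{G(T(k-p)+1-\bar\eta)}{G(T(k-p))}=(k-p)^{\bar\eta-1}+O(T^{-1}),\\
m(k,p)&:=\frac{G'}G(Tk)-\frac{G'}G(T(k-p))=\ln(1-p/k)+O(T^{-1}).
\end{align*}
By the Stirling formula, these estimates hold for $|k-1|\le0.15$, $|p|\le0.8$. Write $V(p)=\sum_{j\ge0}V_jp^j$, and set
$$
\Omega:=\{s\in\R^2:\ T^{-3}\le e^{-s_1}\le0.6,\ |s_2|\le\delta\ln T\}.
$$

The eikonal equation associated with \eqref{eq} is
\begin{equation}\label{HJ}
D\sigma=\sum_{\eta\in\cP}\eps_\eta\,(k-z-\bar D\sigma)^{\bar\eta-1}.
\end{equation}
Here $\sigma(k,z,\eps)$ is a power series vanishing at $\eps=0$, and $D$, $\bar D$ multiply the monomial $z^j\prod\eps_\eta^{j_\eta}$ by $\xi=j+\sum j_\eta\eta$ and by $\bar\xi$. On such series $D^{-1}$ is bounded and $\bar DD^{-1}$ is isometric in every weighted $\ell^1$-norm of the coefficients. Hence the contraction principle, applied to $\bar D\sigma$, gives a solution of \eqref{HJ} which is independent of $T$ and converges for $|k-1|\le0.12$, $|z|\le0.6$, and small $\eps$. Its linear part is
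\begin{equation}\label{lin}
\sigma=\sum_{\eta\in\cP}\eps_\eta\int_0^1r^{\eta-1}(k-rz)^{\bar\eta-1}dr+O(|\eps|^2).
\end{equation}
Put also $\sigma_0(k,z):=h\int_0^1\ln(1-rz/k)\,dr/r$.

\begin{lemma}\label{l3}
For large $T$ there exists a function $\gamma=\exp(Te_1+S)$, $\Lambda$-periodic in $x$ and holomorphic for $\dist(\im x,\Omega)<1/20$, $|k-1|<1/20$, such that:

{\rm (i)} $S=o(T)$, and \eqref{eq} holds with an error $O(e^{-cT})\gamma$ if $V$ is replaced by $\sum_{j\le T/1000}V_jp^j$;

{\rm (ii)} if $\im x=(\ln(T^2/w_1),0)$ and $k=1+o(1)$, then $\gamma=1+o(1)$;

{\rm (iii)} if $|\im x-(\ln2,-2\beta\ln T)|<1/20$ and $k=1+o(1)$, then
$$
S=T\sigma(k,e_1,(\mu_\eta e_\eta)_{\eta\in\cP})+\sigma_0(1,e_1)+o(1).
$$
\end{lemma}
\begin{proof}
For $s\in\Omega$ and $0<r\le0.1$, consider the Banach algebra of the series $F=\sum F_{\xi,j}e_\xi(k-1)^j$ with the norm
$$
\|F\|_{s,r}:=\sum|F_{\xi,j}|\,e^{-s\cdot\xi+r|\xi|}r^j.
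$$
Unless stated otherwise, $r=0.1$. We have $\|e_1\|\le0.67$. By \eqref{delta} and $|\eta|\le1$, we have $\|\mu_\eta e_\eta\|\le CT^{-2\delta}$ for $\eta\ne1$. Therefore $\|V_j\|\le CT^{1-2\delta}(0.8)^{-j}$. In terms of $S$, equation \eqref{eq} reads
$$
(D-hT^{-1}\partial_k)S=\sum_jV_j(Y+\bar D/T)^j1,\qquad Y:=e_1+\bar DS/T.
$$
We first solve a truncated equation. Let $\bar D'$ agree with $\bar D$ on the $e_\xi$ with $|\xi|\le\delta_1T$, let $\partial'$ agree with $\partial_k$ on the $(k-1)^j$ with $j\le\delta_1T$, and let both vanish on the remaining terms. Then $\|\bar D'/T\|\le\delta_1$ and $\|hT^{-1}\partial'\|\le10h\delta_1$. Fix $\delta_1\le0.01$ with $20h\delta_1\le\min_{\Lambda^*\setminus\{0\}}|\xi|$. On series with zero mean in $x$, the operator $D-hT^{-1}\partial'$ then has an inverse $\mathcal R$ with $\|\bar D\mathcal R\|\le2$. Put
$$
\cN(S):=\sum_jV_j(Y+\bar D'/T)^j1.
$$
On the ball $\|\bar DS\|\le T/100$ we have $\|Y+\bar D'/T\|\le0.69$. So $\|\cN(S)\|\le CT^{1-2\delta}$ there, and $\cN$ has Lipschitz constant $CT^{-2\delta}$ with respect to $\|\bar DS\|$. Denote the mean in $x$ by $\langle\cdot\rangle$. The map $S\mapsto\mathcal R(\cN(S)-\langle\cN(S)\rangle)$ is a contraction. Its fixed point $S'$ satisfies $\|\bar DS'\|\le CT^{1-2\delta}$, and is the same for all $s\in\Omega$, being the limit of the iterates of $0$. Define
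$$
S:=S'+S_0,\qquad S_0(k):=-\frac Th\int_1^k\langle\cN(S')\rangle\,dk.
$$

To estimate $S_0$, take $s=(\ln2,0)$ and drop from $V$ the terms $T\mu_\eta e_\eta m_\eta$ with $\eta_1\le0$. This changes $\cN$, and hence the fixed point, by $O(T^{-1})$. Since $m(k,0)=0$, the modified iteration produces only frequencies with $\xi_1>0$, so that the modified mean vanishes. Thus $\langle\cN(S')\rangle=O(T^{-1})$, and $S_0=O(|k-1|)$.

(i) The terms of $\cN$ with $j>T/1000$ are $O(e^{-cT})$. The operators $\bar D-\bar D'$ and $\partial_k-\partial'$ have norm $O(e^{-cT})$ from $r=0.1$ to $r=0.075$. For $1\le l\le T/1000$, the operator $(Y+\bar D/T)^l$ has norm at most $(0.7)^l$ from $r=0.075$ to $r=0.05$, because $\bar D$ has norm at most $15l$ when $r$ decreases by $0.025/l$. Now (i) follows from the identity
$$
(Y+\tfrac{\bar D}T)^j-(Y+\tfrac{\bar D'}T)^j=\sum_{l<j}(Y+\tfrac{\bar D}T)^l\,\tfrac{\bar D-\bar D'}T\,(Y+\tfrac{\bar D'}T)^{j-l-1}.
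$$

(ii) For this value of $s$ we have $\|T\mu_\eta e_\eta\|=O(T^{-1})$ for all $\eta$, including $\eta=1$. The contribution of $m$ to $\cN$ is $O(\|Y\|)$. Hence $\|\bar DS'\|\le CT^{-1}(1+\|\bar DS'\|)$, and $Te_1+S'=O(T^{-1})$.

(iii) Take $s=(\ln2,-2\beta\ln T)$. By the choice of $\beta$, we have $\|T\mu_\eta e_\eta\|=o(1)$ for $\eta\notin\cP\cup\{1\}$. Put $S'':=T\sigma(k,e_1,(\mu_\eta e_\eta))+\sigma_0(k,e_1)$. The corresponding $Y$ equals $e_1+\bar D\sigma+O(T^{-1})$, and $\|\bar DY\|\le C$. Since
$$
(Y+\bar D'/T)^j1-Y^j=\sum_{l<j}(Y+\bar D'/T)^l\,\bar D'(Y^{j-l-1})/T=O(j^2(0.7)^jT^{-1}),
$$
we get $\cN(S'')=V(Y)+o(1)$. By \eqref{HJ}, this equals $DS''+o(1)$. Also $T^{-1}\partial'S''=o(1)$. So $S''$ is a fixed point of the contraction up to $o(1)$, and $S'=S''+o(1)$.
\end{proof}

Let $|t-T|\le T^{1-\delta}$. Define $\alpha_\xi$ by \eqref{sub} for $|\xi|\le0.6\,T$, and put $\alpha_\xi=0$ otherwise. By Lemma \ref{l3} (i),
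\begin{equation}\label{gam}
|\gamma_\xi(k)|\le\exp(Te^{-s_1}+s\cdot\xi+o(T)),\qquad s\in\Omega.
\end{equation}
For $|\xi|\le0.6\,T-1$, the $\xi$-th Fourier component of \eqref{eq} holds up to $e^{-cT}$ times the same bound, because the truncation of $V$ produces an exponentially small error for $|p|\le0.6$. Further, $|\Gamma(z)|\le\Gamma(\re z)$ for $\re z>0$, and $G'/G$ is bounded in the region concerned, so that
$$
|G(\kappa)/G(\kappa-\bar\xi)|\le e^{C|\kappa-T|}\,G(T)/G(T-\xi_1).
$$
In \eqref{gam} take $s_2=-\delta\,{\rm sign}(\xi_2)\ln T$. Take $e^{-s_1}=\max\{\xi_1,1\}/T$ if $\xi_1\ge0$, and $e^{-s_1}=T^{-3}$ if $\xi_1<0$. The Stirling formula then gives, for $|\zeta|\le T/25$,
\begin{equation}\label{al}
|\alpha_\xi(\bar t+\zeta)|\le K(\xi)e^{C|\zeta|},\qquad K(\xi):=e^{-\varphi(\xi_1)+o(T)}\,T^{-\delta\dist(\xi,\R_+)},
\end{equation}
\begin{equation}\label{res}
|\rho_\xi(\bar t+\zeta)|\le K(\xi)e^{C|\zeta|+|\zeta|^2/4h}\times\begin{cases}e^{-cT},&|\xi|\le0.6\,T-1,\\1,&\text{otherwise}.\end{cases}
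\end{equation}

Now replace $\alpha_\xi$ by its Taylor polynomial at $\bar t$ of degree $\lfloor T/25\rfloor$. By the Cauchy estimate on the circle $|\zeta|=j$, its $j$-th coefficient is at most $K(\xi)C^j/j!$. For $|\zeta|\le T^{2/3}$, the replacement changes $\alpha_\xi$ and $\alpha_\xi'$ by at most $K(\xi)e^{-cT\ln T}$. For $|\zeta|>T^{2/3}$, the factor $e^{|\zeta|^2/4h}$ exceeds $e^{cT}$. Hence the polynomials satisfy \eqref{al} and \eqref{res} for all $\zeta\in\C$. Put
$$
\cW f:=\sum_\xi e_\xi\alpha_\xi(\bar t-a^*)f,\qquad f\in\cK.
$$

\begin{lemma}\label{l4}
We have $\|L(t)\cW f\|_{0.55}\le e^{-cT}\|f\|$, and $P\cW=1+o(1)$ on $\cK$.
\end{lemma}
\begin{proof}
For a polynomial $q$,
\begin{equation}\label{packet}
[e_\xi q(a^*)f](\xi+\bar\zeta)=|q(\zeta)|\,e^{-|\zeta|^2/2h}\|f\|.
\end{equation}
There are $O(T^2)$ terms in \eqref{rho}. Those with $|\xi|\le0.6\,T-1$ are estimated by \eqref{res} and \eqref{phi}. For the other terms either $\dist(\xi,\R_+)\ge T/10$, or $\xi_1\ge0.59\,T$. In both cases $K(\xi)e^{\varphi_{0.55}(\xi)}\le e^{-T}$. This proves the first claim.

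By \eqref{barg}, $P\cW=\sum_\xi\alpha_\xi(\bar t+\bar\xi)e^{-|\xi|^2/2h}U_\xi$. The terms with $|\xi|>T^{2/3}$ contribute $o(1)$ by \eqref{al}. For the others, Lemma \ref{l3} (ii) gives $\alpha_\xi(\bar t+\bar\xi)=\delta_{\xi,0}+o(1)e^{C|\xi|}$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}\label{ss42}

Set
$$
{\bf v}_0:=(\ln(T^2/w_1),\,2\beta\ln T),\qquad{\bf v}:={\bf v}_0+(\varsigma,0),\qquad t:=\tau_0+h{\bf v},\qquad L:=L(t).
$$
A quantity will be called {\em negligible} if it is $O(e^{-\varphi(T)-cT})$.

\medskip
{\em Step 1. Reduction to the lowest Landau level.} Let $u$ be in the domain of $L$. By Lemma \ref{l4} there is $f\in\cK$ with $P\cW f=Pu$. Applying Lemma \ref{l2} to $u$ and to $u-\cW f$, we get
\begin{equation}\label{u}
\|u\|_1\le e^{o(T)}\|f\|+C_T\|Lu\|,\qquad\|u-\cW f\|_{0.55}\le e^{-cT}\|f\|+C_T\|Lu\|.
\end{equation}
We test $Lu$ against an approximate solution of the adjoint equation, cut off halfway between the momenta $0$ and $t$. Let $\tilde\gamma$, $\tilde\alpha_\xi$, $\tilde\rho_\xi$ be constructed as in Subsection \ref{ss41}, with $w_\eta$ replaced by $\overline{w_\eta}=w_{-\eta}$. Let $g$ be a unit vector in the lowest Landau level of $e_{-t}\cH$. Put
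$$
\tilde u:=\sum_\xi\chi(\xi_1)\,e_{t-\xi}\tilde\alpha_\xi(\bar t+a^*)g,\qquad\chi(s):=\int_s^\infty e^{-4(r-T/2)^2/T}dr.
$$
Since $L^*e_t=e_tL(-t)$, we have
$$
L^*\tilde u=\sum_{\xi,\eta}\overline{w_\eta}\big(\chi(\xi_1)-\chi(\xi_1+\eta_1)\big)e_{t-\xi-\eta}\tilde\alpha_\xi(\bar t+a^*)g+\sum_\xi\chi(\xi_1)e_{t-\xi}\tilde\rho_\xi(\bar t+a^*)g.
$$
Let $r_1$ be the part of the first sum with $\xi\in\mathcal I:=\{\xi\in\Lambda^*:|\xi-T/2|\le T/200\}$, and put $r_2:=L^*\tilde u-r_1$. Each term of $r_2$ carries a factor $e^{-cT}$, which comes from \eqref{res}, from $\chi$, or from $T^{-\delta\dist(\xi,\R_+)}$. Hence \eqref{al}--\eqref{packet} and \eqref{phi} give
$$
\int[r_1]e^{-\varphi_{0.55}}d\xi\le e^{-\varphi(T)+o(T)},\qquad\int[r_2]e^{-\varphi_1}d\xi\le e^{-\varphi(T)-cT}.
$$
Now $\langle r_1,\cW f\rangle=\langle\tilde u,Lu\rangle-\langle r_2,u\rangle-\langle r_1,u-\cW f\rangle$. By \eqref{br} and \eqref{u},
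\begin{equation}\label{red}
|\langle r_1,\cW f\rangle|\le e^{-\varphi(T)-cT}\|f\|+C_T\|Lu\|.
\end{equation}
On the other hand, \eqref{pair} yields $\langle r_1,\cW f\rangle=\sum_{\tau\in\Lambda^*}\mathfrak m(\tau)\langle g,e_{\tau-t}f\rangle$, where
\begin{equation}\label{m}
\mathfrak m(\tau):=\sum_{\xi\in\mathcal I}\sum_\eta w_\eta\big(\chi(\xi_1)-\chi(\xi_1+\eta_1)\big)\int\alpha_{\tau-\xi-\eta}(\bar\tau-\zeta)\,\overline{\tilde\alpha_\xi(\bar\tau+\zeta)}\,d\mathfrak g(\zeta).
\end{equation}
By \eqref{al}, $|\mathfrak m(\tau)|\le\exp(-\varphi(T)+o(T)+C|\tau-t|\ln T)$. In view of \eqref{barg}, the terms with $|\tau-\tau_0|>\sqrt T$ form an operator of negligible norm. For the remaining $\tau$ we restrict the integral in \eqref{m} to $|\zeta|\le\sqrt T$, and return from the Taylor polynomials to the functions \eqref{sub}. The errors are again negligible.

\medskip
{\em Step 2. An integral representation of $\mathfrak m(\tau)$.} Put $\gamma^\sharp(x,k):=\overline{\tilde\gamma(-\bar x,\bar k)}$. This function satisfies \eqref{gam}, and satisfies Lemma \ref{l3} (iii) with $\sigma$ replaced by $\sigma^\sharp(k,z,\eps):=\overline{\sigma(\bar k,\bar z,\bar\eps)}$. Below, $\gamma$ is taken at $k=(\tau^--\zeta)/T$, and $\gamma^\sharp$ at $k=(\tau^++\bar\zeta)/T$. Set
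$$
N:=T^2(w_1/T^2)^{\tau_1}G(\tau^--\zeta)G(\tau^++\bar\zeta).
$$
The Euler integral $1/G(z)=\int_0^\infty e^{-Tp}p^{z-1}dp$ gives
$$
w_\eta\alpha_{\tau-\xi-\eta}\overline{\tilde\alpha_\xi}=N\mu_\eta\,\gamma_{\tau-\xi-\eta}\,\gamma^\sharp_\xi\iint e^{-T(p+q)}p^{\bar\xi+\bar\eta-\zeta-1}q^{\tau^+-\xi+\bar\zeta-1}dp\,dq.
$$
For $\xi\in\mathcal I$, the part outside the square $p,q\in[0.49,0.51]$ is $O(e^{-cT})$ relative to the integral of the modulus. The latter is the quantity we used to derive \eqref{al}. So we may restrict the integration to this square with a negligible error. On the square,
\begin{equation}\label{conc}
\Theta+\tfrac1{12}\ln^2(p/q)\le-c\big((p-\tfrac12)^2+(q-\tfrac12)^2\big),\qquad\Theta:=\tfrac12\ln(4pq)+1-p-q.
\end{equation}

Next we extend the sum from $\xi\in\mathcal I$ to all $\xi\in\Lambda^*$. Write $\xi_1=T(1/2+d)$, and apply \eqref{gam} with $s_1=\ln2$ to both Fourier coefficients. Since $|N|=e^{-\varphi(T)+o(T)}$, the term with index $\xi$ is bounded by
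$$
e^{-\varphi(T)+o(T)+C|d|}\,T^{-\delta|\xi_2|}\max_{p,q}e^{T(\Theta+d\ln(p/q)-4d^2)}\le e^{-\varphi(T)+o(T)-Td^2/2}\,T^{-\delta|\xi_2|}.
$$
Thus the added terms are negligible. Finally we insert
$$
\chi(\xi_1)-\chi(\xi_1+\eta_1)=\sqrt{\frac T{16\pi}}\int_\R e^{-Tv^2/16+iv(\xi_1-T/2)}\int_0^{\eta_1}e^{ivr}dr\,dy_2,\qquad v:=y_2+i\ln\frac pq.
$$
We have $p^{\bar\xi}q^{-\xi}e^{iv\xi_1}=e_\xi(y_2,-\ln pq)$, so the sum over $\xi$ is a Fourier coefficient of a product. Up to a negligible error, and with a constant $C>0$,
\begin{equation}\label{int}
\mathfrak m(\tau)=C\sqrt T\int NR\,q^{\tau^+}e^{-i\tau\cdot X-T(p+q+v^2/16+iv/2)}\,\gamma(X)\,\gamma^\sharp(X+(y_2,-\ln pq)),
\end{equation}
where
$$
R:=p^{-\zeta-1}q^{\bar\zeta-1}\sum_\eta\mu_\eta e_\eta(X)p^{\bar\eta}\int_0^{\eta_1}e^{ivr}dr.
$$
The integration in \eqref{int} is over $\zeta$ (with respect to $d\mathfrak g$), over $p,q,y_2$, and over $X$ in the torus $\R^2/\Lambda$ shifted by $i(\ln2,-2\beta\ln T)$. We parametrize this torus by
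$$
X=x+(y_1+i\ln2,\,-\ln2-2i\beta\ln T),\qquad x\in\cL/\Lambda,\quad|y_1|\le\pi.
$$
Then $\mu_\eta e_\eta(X)=2^{-\eta}e^{i\eta_1y_1}\eps_\eta(x)$ for $\eta\in\cP$, and $e^{-i\tau\cdot X}=e^{-i\tau\cdot x-i\tau_1y_1}2^{\tau^+}T^{-2\beta\tau_2}$.

\medskip
{\em Step 3. The saddle point.} Put $\nu:=\tau/T$, $z:=e^{iy_1}/2$, and $z^\sharp:=e^{i(y_1+y_2)}/2$. Since $S=o(T)$, and $G'/G=o(1)$ at the points $T+o(T)$, the product $N\gamma\gamma^\sharp$ differs from its value at $\zeta=0$ by a factor $e^{o(1)|\zeta|}$. Also $\int p^{-\zeta}q^{\bar\zeta}d\mathfrak g(\zeta)=e^{-h\ln p\ln q}$. Hence, by Lemma \ref{l3} (iii) and the Stirling formula, the integration over $\zeta$ turns the integrand of \eqref{int} into
$$
CT^3\,e^{-{\bf v}_0\cdot\tau-i\tau\cdot x}\,e^{T\Psi}\Big(\frac zq\,e^{\sigma_0(1,z)+\sigma_0(1,z^\sharp)-h\ln p\ln q}\int_0^1e^{ivr}dr+o(1)\Big),
$$
where, with $\eps=\eps(x)$,
\begin{align*}
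\Psi:={}&\sum_\pm\nu^\pm(1-\ln\nu^\pm)-i\nu_1y_1+\nu^+\ln(2q)-p-q-\frac{v^2}{16}-\frac{iv}2+z+z^\sharp\\
&+\sigma\big(\nu^-,z,(2^{-\eta}e^{i\eta_1y_1}\eps_\eta)\big)+\sigma^\sharp\big(\nu^+,z^\sharp,(2^{-\eta}e^{i\eta_1(y_1+y_2)}(pq)^{-i\eta_2}\eps_\eta)\big).
\end{align*}
This formula holds on the real domain of integration. It also holds, with holomorphic dependence, for $(y_1,y_2,p,q)$ in a complex neighbourhood of $(0,0,\frac12,\frac12)$ and for complex $x_2$, $\tau$ as in the theorem.

For $\nu=(1,0)$ and $\eps=0$, the point $(0,0,\frac12,\frac12)$ is critical for $\Psi$, with critical value $2$. On the real domain,
$$
\re\Psi-2=\Theta+\tfrac1{16}\ln^2(p/q)-\tfrac1{16}y_2^2+\tfrac12\big(\cos y_1+\cos(y_1+y_2)\big)-1.
$$
By \eqref{conc}, this point is the unique maximum of $\re\Psi$, and is non-degenerate. Since $\nu\to(1,0)$ and $\eps\to0$, the integral outside a small ball around it is negligible. In the ball we apply \eqref{saddle}. The limit of the amplitude at the critical point is non-zero and independent of $x$ and $\tau$. Define $\Phi(\nu,\eps)$ as the critical value of $\Psi-2$, and $A(x,\tau)$ as the ratio of the integral over the ball to its main term. We obtain
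\begin{equation}\label{mI}
\mathfrak m(\tau)=N_T\,e^{-{\bf v}_0\cdot\tau}\big(I(\tau)+O(e^{-cT})\big),\qquad|N_T|=e^{2T+o(T)},
\end{equation}
with $N_T$ independent of $\tau$.

The first derivatives of $\Phi$ equal those of $\Psi$ at the critical point. Thus $\nabla_\nu\Phi=0$ at $\nu=(1,0)$, $\eps=0$. By \eqref{lin}, at the same point
$$
\frac{\partial\Phi}{\partial\eps_\eta}=\int_0^{1/2}r^{\eta-1}(1-r)^{\bar\eta-1}dr+2^{\bar\eta-\eta}4^{i\eta_2}\int_0^{1/2}r^{\bar\eta-1}(1-r)^{\eta-1}dr={\rm B}(\eta,\bar\eta).
$$
This proves \eqref{Phi}.

\medskip
{\em Step 4. Conclusion.} Put $U:=U_{-h{\bf v}/2}$. For $\tau=\tau_0+\theta$, formula \eqref{barg} gives
$$
Pe_{\tau-t}P=e^{\theta\cdot{\bf v}-h|{\bf v}|^2/2}\,UPe_\theta PU.
$$
Moreover, $|N_T|e^{-{\bf v}_0\cdot\tau_0}=e^{-\varphi(T)+o(T)}$. Combining \eqref{red} with \eqref{mI}, and taking the supremum over $g$, we find
$$
\|\cM Uf\|\le e^{-cT}\|f\|+C_T\|Lu\|.
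$$
At rational flux, we take $u$ in the fibre which $U$ maps onto the fibre from the hypothesis of the theorem. The assumed lower bound on $\cM$ now yields $\|f\|\le C_T\|Lu\|$. Since $\|Pu\|\le2\|f\|$, Lemma \ref{l2} shows that $L$ is bounded below. \qed

\subsection{Proof of Theorem \ref{t2}}\label{ss43}

Fix $E\in\R$. By Proposition \ref{p1} and Theorem \ref{t1}, it suffices to choose $\beta$, $\varsigma$, $\tau_0$ and $\cH$ so that $\|\cM f\|\ge e^{-o(T)}\|f\|$ along some sequence $T\to\infty$. We take $T$ integer.

\medskip
{\em Case 1: $\cP\subset\R$.} Take $\beta=0$ and $\tau_0=T$. The function $\exp(T\Phi((1,0),\eps(x)))$ is constant on each component of $\cL/\Lambda$. Let $n_T=e^{o(T)}$ be its maximal modulus. After division by $n_T$, it converges along a subsequence to a locally constant function $\varpi\not\equiv0$. Since $\nabla_\nu\Phi=o(1)$ at the points concerned, we have $|I(T+\theta)|\le Cn_Te^{|\theta|}$, and for each fixed $\theta$,
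$$
I(T+\theta)/n_T\to\varpi_\theta:=\int_{\cL/\Lambda}e^{-i\theta\cdot x}\varpi(x)\,dx_2.
$$
The $\varpi_\theta$ are the Fourier coefficients of a non-zero measure. They vanish unless $\theta\in\Lambda^*\cap\R=:\theta_0\Z$. By \eqref{barg}, $\cM/n_T$ converges in norm to $F(e^{\varsigma\theta_0}U_{\theta_0})$, where
$$
F(z):=\sum_{j\in\Z}\varpi_{j\theta_0}e^{-j^2\theta_0^2/2h}z^j.
$$
The function $F$ is holomorphic in $\C\setminus\{0\}$, is not identically zero, and does not depend on $\varsigma$. Choose $\varsigma$ so that $F$ has no zeros on the circle $|z|=e^{\varsigma\theta_0}$. As $U_{\theta_0}$ is unitary, the limit operator is invertible, and we are done.

\medskip
{\em Case 2: $\cP\not\subset\R$.} Take $\varsigma=0$. Choose the small number $\beta$ so that $\beta\eta_2>0$ for some $\eta\in\cP$, and so that
\begin{equation}\label{gen}
\ell(\xi)\notin\{0,-1/2\},\qquad\xi\in\Lambda^*\setminus\R.
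\end{equation}
Then $\ell$ is injective on $\Lambda^*$. Let $\eta'$ maximize $\ell$ on $\cP\setminus\R$, so that $1/2<\ell(\eta')\le1-\delta$. Put
$$
B:={\rm B}(\eta',\overline{\eta'}),\qquad\lambda:=TB|\eps_{\eta'}(0)|,\qquad Z':=\{\omega\in\cL:\eps_{\eta'}(\omega)>0\}.
$$
Then $\lambda$ is a positive multiple of $T^{2\ell(\eta')-1}$. The set $Z'$ is independent of $T$, is a finite union of cosets of $\Lambda$, and meets every line of $\cL$. We will take
$$
\tau_0:=T+\lfloor\lambda\rfloor\eta'\quad\text{or}\quad\tau_0:=T+\lfloor\lambda\rfloor\eta'+\tfrac12,
$$
the latter only if $\frac12\in\Lambda^*$.

\medskip
{\em Step 1. The critical points in \eqref{I}.} Let $\omega\in Z'$ and $x=\omega+(0,y)$. Consider the finite family $\varrho(\omega)$ of parameters which consists of
$$
\eps_{\eta'}(\omega)=\frac\lambda{TB},\qquad\eps_\eta(\omega)\ \ (\eta\in\cP\cap\R),\qquad\frac{\eps_\eta(\omega)}{\eps_{\eta'}(\omega)}\ \ (\eta\in\cP\setminus\R,\ \eta\ne\eta').
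$$
Since $e_1(\omega)=1$, each of them has the form
\begin{equation}\label{mono}
{\rm const}\cdot T^{2\ell(\xi)}e_\xi(\omega),\qquad\xi\in\Lambda^*,\quad\ell(\xi)<0.
\end{equation}
Put $\nu_*:=1+\lambda\eta'/T\in\R^2$. The dependence of $\Phi(\nu_*,\eps(x))$ on $y$ comes only from the $\eps_\eta$ with $\eta\notin\R$. So by \eqref{Phi},
$$
-i\lambda\eta_2'y+T\Phi(\nu_*,\eps(x))=T\Xi_0(\varrho(\omega))+\lambda\,\Xi(y,\varrho(\omega)).
$$
Here $\Xi_0$ and $\Xi$ are holomorphic for small $\varrho$ and independent of $T$ and $\omega$, with $\Xi_0(0)=0$ and $\Xi(y,0)=e^{i\eta_2'y}-i\eta_2'y$. Hence there is a non-degenerate critical point $y_\omega=o(1)$. Its critical value $S_\omega$ equals $T$ times a convergent power series in $\varrho(\omega)$ without constant term. By \eqref{mono} and \eqref{gen},
\begin{equation}\label{S}
S_\omega=\sum_{-1/2<\ell(\xi)<0}C_\xi\,T^{1+2\ell(\xi)}e_\xi(\omega)+C_*e_{1/2}(\omega)+o(1).
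\end{equation}
The sum is finite, and the complex constants $C_\xi$, $C_*$ do not depend on $T$ or $\omega$. Moreover, $e_{1/2}(\omega)=\pm1$, and $C_*=0$ unless $\frac12\in\Lambda^*$.

Let $I_\omega(\tau)$ be the part of \eqref{I} over a fixed small arc $|y|\le y_0$ around $\omega$; it is holomorphic in $\tau$. For $\tau=T\nu_*+\theta'$ with complex $\theta'=O(\sqrt\lambda)$, the exponent in \eqref{I} equals
$$
-i\tau\cdot\omega+T\Xi_0+\lambda\Xi-i\theta'\cdot d(y)+o(1),\qquad d(y):=(0,y)+i\nabla_\nu\Phi(\nu_*,\eps(x)).
$$
Here $d_\omega:=d(y_\omega)=o(1)$ and $d'(y)=(0,1)+o(1)$. Move the arc so that it passes through $y_\omega$, and rescale by $\lambda^{-1/2}$. Dominated convergence gives
\begin{equation}\label{Iw}
I_\omega(\tau_0+\theta)=\frac{\sqrt{2\pi/\lambda}}{|\eta_2'|}\,e^{S_\omega-i\tau_0\cdot\omega}\,e^{-i\theta\cdot(\omega+d_\omega)}\,Q_\omega(\theta/\sqrt\lambda),
\end{equation}
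where $Q_\omega(s)$ is holomorphic, and tends to $\exp(-s_2^2/(2\eta_2'^{\,2}))$ uniformly for $s\in\C^2$, $|s|\le2$.

Put $n_T:=\lambda^{-1/2}\max_\omega e^{\re S_\omega}=e^{o(T)}$. For real $\theta$ with $|\theta|\le\sqrt T$, the integrand of $I(\tau_0+\theta)$ is bounded on the whole line through $\omega$ by
$$
\exp\big(\re S_\omega+\lambda(\cos\eta_2'y-1)+o(\lambda)+|\theta|\big).
$$
Recall that $\|Pe_\theta P\|=e^{-|\theta|^2/2h}$. Therefore the complement of the arcs, as well as the terms with $|\theta|>\sqrt\lambda$, contribute $O(n_Te^{-c\lambda})$ to $\cM$.

\medskip
{\em Step 2. Aligning the phases.} Let $Z$ be the set of $\omega\in Z'$ for which the real part of the sum in \eqref{S} is maximal for all large $T$. It is a non-empty union of cosets of $\Lambda$. Since this real part is a finite combination of positive powers of $T$, the points of $Z'\setminus Z$ contribute $O(n_TT^{-m})$ to $\cM$, for every $m$.

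There is a sequence of integers $T\to\infty$ along which the imaginary part of the sum in \eqref{S} tends to $0$ modulo $2\pi$, for all $\omega$. Indeed, given finitely many real numbers $r_j$ and $\epsilon>0$, the set of $s\in\R$ such that $\dist(r_js,2\pi\Z)<\epsilon$ for all $j$ has bounded gaps. Using this, adjust the powers $T^{1+2\ell(\xi)}$ one after another, in increasing order of the exponents, which lie in $(0,1)$. A bounded change of one power changes the lower powers by $o(1)$. The final rounding of $T$ changes all the powers by $o(1)$.

For the first choice of $\tau_0$, the factor $e^{-i\tau_0\cdot\omega}$ is constant on $Z'$. Hence, along our sequence and up to a common factor, the weights $e^{S_\omega-i\tau_0\cdot\omega}$, $\omega\in Z$, tend to $e^{\pm C_*}$, where $\pm1=e_{1/2}(\omega)$. If $\cos(\im C_*)\ne0$, the real parts of these two numbers have the same sign. Otherwise $\frac12\in\Lambda^*$, and we make the second choice of $\tau_0$. The limits then become $\pm e^{\pm C_*}$, and have the same argument. In either case, after changing the common factor, the weights tend to numbers $\varpi_\omega$ with
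\begin{equation}\label{pos}
\re\varpi_\omega>0,\qquad\omega\in Z.
\end{equation}

{\em Step 3. The lower bound.} Take $n$ and $\cH$ from Lemma \ref{l1} for this set $Z$. Replace $Q_\omega$ in \eqref{Iw} by its Taylor polynomial $\tilde Q_\omega$ of degree $2n$, and extend the sum in \eqref{M} to all $\theta\in\Lambda^*$. The error in $\cM$ is $O(n_T\lambda^{-n-1/2})$.

Let $f,g\in\cK$. By \eqref{loc}, $f\bar g$ extends to an entire function on $\C^2$:
$$
(f\bar g)(\omega+x)=f_\omega(x^+)\,\overline{g_\omega(\overline{x^-})}\,e^{-bx^+x^-/2}.
$$
The numbers $\langle g,e_\theta f\rangle$ are, up to a constant factor, the Fourier coefficients of its $\Lambda$-periodization. Summing the Fourier series, we obtain
\begin{equation}\label{form}
\frac{\langle g,\cM f\rangle}{n_T'}=\sum_{\omega\in Z}(\varpi_\omega+o(1))\,\big(\tilde Q_\omega(i\lambda^{-1/2}\nabla)(f\bar g)\big)(\omega+d_\omega)+O(\lambda^{-n-1/2})\|f\|\|g\|,
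\end{equation}
where $|n_T'|$ is comparable to $n_T$.

Let $(J_j'f)_\omega$ and $(J_j''g)_\omega$ be the $j$-th Taylor coefficients at $z=0$ of the functions
$$
f_\omega(d_\omega^++z)\,e^{-bd_\omega^-z/2}\qquad\text{and}\qquad g_\omega(\overline{d_\omega^-}+z)\,e^{-b\overline{d_\omega^+}z/2}.
$$
Since $d_\omega\to0$, the maps $J_j'$ and $J_j''$ converge in norm to $J_j$. Expanding $f\bar g$ at $\omega+d_\omega$, we rewrite the sum in \eqref{form} as
\begin{equation}\label{jets}
\sum_{\omega\in Z}\ \sum_{j+l\le2n}\lambda^{-(j+l)/2}\,(\varpi_\omega C_{jl}+o(1))\,(J_j'f)_\omega\,\overline{(J_l''g)_\omega},
\end{equation}
where
$$
C_{jl}:=e^{\partial_2^2/(2\eta_2'^{\,2})}\big((x^+)^j(x^-)^l\big)\Big|_{x=0}=\frac{|\eta_2'|}{\sqrt{2\pi}}\int_\R(iy)^j\,\overline{(iy)^l}\,e^{-\eta_2'^{\,2}y^2/2}dy.
$$
The matrix $(C_{jl})_{0\le j,l\le n}$ is the Gram matrix of linearly independent functions, so it is positive definite.

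Given $f\in\cK$, put
$$
\mathcal E(f):=\sum_{j\le n}\lambda^{-j}\|J_j'f\|^2.
$$
By Lemma \ref{l1}, $\mathcal E(f)\ge c\lambda^{-n}\|f\|^2$ for large $T$. By the same lemma, $(J_j'')_{j<n}$ has a uniformly bounded right inverse. Hence there is $g\in\cK$ with $\|g-f\|=o(1)\|f\|$ and $J_j''g=J_j'f$ for all $j<n$. Then also $J_n''g=J_n'f+o(1)\|f\|$.

For this $g$, the terms of \eqref{jets} with $j,l\le n$ have total real part at least $c\,\mathcal E(f)$, by \eqref{pos} and the positivity of $(C_{jl})$. The terms with $j>n$ or $l>n$ are $O(\lambda^{-(n+1)/2}\|f\|\,\mathcal E(f)^{1/2})$. Thus these terms, and the remainder in \eqref{form}, are $o(\mathcal E(f))$. We conclude that
$$
\|\cM f\|\ge c\,n_T\lambda^{-n}\|f\|\ge e^{-o(T)}\|f\|,\qquad f\in\cK.
$$
This settles Case 2. Since $E$ was arbitrary, the theorem is proved. \qed

\end{document}
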